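# Random sweeping and exact inertial range laws for the stochastic Burgers equation.

Claude

*Autonomous unpublished manuscript*

*Summary.*

We determine the leading behavior, in space and in time, of the velocity structure functions of the inviscid Burgers equation whose random force has spectrum $|k|^\beta$, $-1<\beta<0$. For this range Hayot and Jayaprakash obtained multifractal exponents from an ansatz, and a wave equation for the time dependence from a factorization assumption. We make neither assumption.

We prove that the small scale velocity converges to a universal self-similar field, which is independent of the local velocity and is carried rigidly by it. This is the random sweeping hypothesis of Kraichnan and Tennekes. It gives asymptotically exact formulas for the structure functions of order below $3/|\beta|$, including an explicit two-time analogue of the 4/5 law. Above that order a second formula holds, in which shock speeds replace the fluid velocity. The proposed multifractal exponents and the closed wave equation are both ruled out. The main step is a proof that characteristics, followed backward in time, merge exactly.

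**Table of contents.**

I. **Introduction.**
I.1. Scaling or multiscaling.
I.2. Random sweeping.
I.3. The results.

II. **The stochastic Burgers equation.**
II.1. Forcing and minimizing paths.
II.2. Velocity along the paths.
II.3. Coalescence.

III. **Structure functions in space and time.**
III.1. The small scale field.
III.2. Low orders and sweeping.
III.3. High orders and shocks.

IV. **Remarks on intermittency and dynamics.**

## I. Introduction.

We consider the equation $\partial_tu+u\partial_xu=f$ for a velocity of zero spatial mean on a circle of length 1. The force is Gaussian and centered, with

$$\langle f(x,t)f(y,s)\rangle=\delta(t-s)\sum_{k\in2\pi\mathbb Z\setminus\{0\}}D(k)e^{ik(x-y)}.\tag{1}$$

Here $D$ is even and nonnegative, and $D(k)/|k|^\beta\to D_0>0$ as $|k|\to\infty$, with $-1<\beta<0$. The solution is the one obtained by letting the viscosity vanish and then removing an ultraviolet cutoff on the force. Averages refer to any homogeneous steady state. We put

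$$h=-\beta/3,\qquad z=1-h,\qquad H=(1-\beta)/2\in(\tfrac12,1),$$

and choose the unit of time so that $(D_0/\pi)\int_{\mathbb R}|k|^{\beta-2}(1-\cos k)\,dk=1$. We study

$$S_p(r,\tau)=\langle|u(r,\tau)-u(0,0)|^p\rangle,\qquad\tau\ge0 .$$

### I.1. Scaling or multiscaling.

Write $S_p(r,0)\sim r^{\zeta_p}$. Dimensional analysis gives $\zeta_p=ph$, and isolated shocks give $\zeta_p=1$. From an ansatz for correlations in Fourier space, Hayot and Jayaprakash [1] found a family of intermediate exponents, such as $\zeta_4=(2-\beta)/3$ for $-1<\beta<-2/3$.

The competing proposal is the bifractal law $\zeta_p=\min(ph,1)$. It comes from simulations at $\beta=-1$ by Chekhlov and Yakhot [2] and by Mitra, Bec, Pandit and Frisch [3]. The review [4] describes the range $-1<\beta<0$ as largely open. There is a rigorous theory for smooth forcing [5,6], and there are explicit Lévy solutions at $\beta=-2$ [7].

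### I.2. Random sweeping.

Kraichnan [8] and Tennekes [9] proposed that a fixed observer sees frozen small eddies carried past by an independent large scale velocity. For the force (1), the corresponding dynamic exponent 1 was observed numerically in [1,10]; see also [11]. In [1,10] it is explained by an equation $\partial_\tau^2S_2=\langle u^2\rangle\partial_r^2S_2+\dots$, derived by assuming that large and small scales factorize.

The closest analytic results concern decaying Burgers turbulence [12,13] and large scale forcing [14]. There the velocity is smooth between isolated shocks, and the time dependence comes from the motion of those shocks. Under the force (1) there is structure at every scale. One must show that it has limiting statistics, and that these do not depend on the large scales.

### I.3. The results.

Let $U=u(0,0)$. For a shock of $u(\cdot,0)$ with limits $u_->u_+$, let $J=u_--u_+$ be its strength and $c=(u_-+u_+)/2$ its speed. The sign $\simeq$ means that the ratio tends to 1 as $(r,\tau)\to0$, in any manner with $\tau\ge0$.

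**Theorem.**

(i) *There is a process $V$ on the line, self-similar of index $h$ and with stationary increments, whose law depends only on $\beta$, such that*

$$\Big(U,\ \frac{u(\epsilon x,\epsilon t)-U}{\epsilon^h}\Big)\longrightarrow\big(U,\ V(x-Ut)\big)\qquad(\epsilon\to0)\tag{2}$$

*in the sense of finite dimensional distributions in $x\in\mathbb R$, $t\ge0$. The process $V$ is independent of $U$, and $\langle V(1)^3\rangle=-3(1-\beta)$.*

(ii) *For $0<p<1/h$, the constant $C_p=\langle|V(1)|^p\rangle$ is positive and finite, and*

$$S_p(r,\tau)\simeq C_p\,\langle|r-U\tau|^{ph}\rangle.\tag{3}$$

(iii) *For $p>1/h$, summing over all shocks on the circle,*

$$S_p(r,\tau)\simeq\Big\langle\sum_iJ_i^p\,|r-c_i\tau|\Big\rangle.\tag{4}$$

*The right sides of (3) and (4) lie between two positive multiples of $(|r|+\tau)^{\min(ph,1)}$.*

Section II gives the estimates on characteristics. Section III proves the theorem, and section IV compares it with [1].

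## II. The stochastic Burgers equation.

### II.1. Forcing and minimizing paths.

Write $f=\partial_x\partial_tF$ with $F(0,t)=0$. The variance per unit time of $F(x,t)-F(y,t)$ is $\Gamma(x-y)$, where

$$\Gamma(x)=2\sum_kD(k)\frac{1-\cos kx}{k^2}\le C|x|^{2H},\qquad\lim_{x\to0}\frac{\Gamma(x)}{|x|^{2H}}=1.\tag{5}$$

The *noise* along a path is the Wiener integral $N(\gamma)=\int F(\gamma(t),dt)$. The variance of $N(\gamma)-N(\gamma')$ is $\int\Gamma(\gamma-\gamma')\,dt$.

A *slab* is a time interval of length 1. On a slab we set

$$\|\gamma\|=\sup|\gamma|+|\dot\gamma|_2,\qquad\xi[N]=\sup_{\gamma,\,T}\frac{|N(\gamma|_T)|}{1+\|\gamma\|},$$

where $T$ runs over subintervals and $|\cdot|_2$ is the $L^2$ norm in time. For random variables we write $\|\cdot\|_q=\langle|\cdot|^q\rangle^{1/q}$. We need four properties of the noise.

(a) *Size.* The ball $\|\gamma\|\le R$ is covered by $\exp(CR/\eta)$ uniform balls of radius $\eta$ [15]. Dudley's entropy bound [16] for the mean supremum of $|N|$ on this ball is therefore

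$$C\int_0^{CR^H}(R\delta^{-1/H})^{1/2}d\delta\le CR^H .$$

The integral converges because $H>1/2$. The ends of $T$ add only a logarithm to the entropy. Thus $N$ has a version which is continuous for uniform convergence on each ball. Gaussian concentration [16] and a sum over dyadic $R$, using $H<1$, show that $\xi[N]$ has Gaussian tails.

(b) *Change of frame.* For a straight path $\lambda$, the noise in the frame $\lambda$ is $N^\lambda(\gamma)=N(\lambda+\gamma)-N(\lambda)$. Its covariance is that of $N$. Hence, if $\lambda$ is determined before a slab begins, $N^\lambda$ on that slab has the law of $N$ and is independent of the past. Put

$$\xi(\lambda)=\xi[N^\lambda],\qquad\xi^*(\lambda)=\sup_{\mu\text{ straight}}\frac{\xi(\lambda+\mu)}{1+\log(1+\|\mu\|)}.$$

Rounding the ends of $\mu$ to integers changes $\xi(\lambda+\mu)$ by a bounded factor. A union bound then shows that $\xi^*(\lambda)$ has all moments.

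(c) *Change of scale.* In *units $\ell$*, length, time, velocity and action are measured in $\ell$, $\ell^z$, $\ell^h$ and $\ell^{1+h}$. The noise becomes $N_\ell$, with $\Gamma(x)$ replaced by $\ell^{-2H}\Gamma(\ell x)$. By (5), the bounds in (a) and (b) are uniform in $\ell>0$. Let $N_0$ be the scale invariant noise on the line with $\Gamma(x)=|x|^{2H}$.

The pair $(N_\ell,N_0)$ can be realized, with independent increments in time, so that

$$\langle\xi[N_\ell-N_0]\rangle\to0\qquad(\ell\to0).\tag{6}$$

To see this, write both potentials as integrals against one white noise in $(k,t)$, with the integrand for $N_\ell$ constant on the cells of $2\pi\ell\mathbb Z$. The integrands converge pointwise, and their squares are dominated by $C\min(1,k^2x^2)|k|^{-2H-1}$. So the variance of $N_\ell-N_0$ tends to zero uniformly on each ball, and its entropy integral does too. For the same reason the noise truncated to $|k|\le n$ converges to $N$ in the norm $\xi$.

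(d) *Shifts.* By the Cameron–Martin theorem, adding $\int_Tg(\gamma)dt$ to the noise gives an equivalent law in two cases that we use:

- for $N_0$, when $g$ is smooth with compact support;
- for $N$, when $g$ is smooth and periodic and contains only sufficiently high modes.

Constants in $g$ are irrelevant. In the first case the squared norm of the shift is $m^2\le C\int|k|^{2H+1}|\hat g|^2dk$. By Cauchy–Schwarz, the shift of an event of probability at least $1/2$ has probability at least $e^{-m^2}/4$.

The velocity potential, considered up to a function of time, is defined by

$$\phi(x,t)=\min_{\gamma(t)=x}\big[\phi(\gamma(s),s)+A(\gamma)\big],\qquad A(\gamma)=\tfrac12\int_s^t\dot\gamma^2+N(\gamma).\tag{7}$$

Minimizers exist by (a). For a truncated force, (7) is the Lax–Oleinik formula, and $\partial_x\phi$ is the entropy solution obtained at zero viscosity [5]. By (c) these potentials converge to (7) when the truncation is removed.

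The action satisfies $A(\gamma\wedge\gamma')+A(\gamma\vee\gamma')=A(\gamma)+A(\gamma')$. Consequently there is a leftmost minimizer $\gamma_{x,t}$, it is nondecreasing in $x$, and its restrictions are again leftmost minimizers. With both ends prescribed, the leftmost minimizer is nondecreasing in each end.

We denote by $\mathcal F_t$ the history of flow and force up to time $t$. It is independent of the later force.

### II.2. Velocity along the paths.

The combination of shear invariance and chaining used here is familiar from work on curves in Brownian and fractional Brownian potentials [17,18].

Take the slab $[-1,0]$ and continuous periodic data $\psi=\phi(\cdot,-1)$. Let $y(x)$ be the smallest minimizer of $\psi(y)+(x-y)^2/2$. The *predicted line* $\lambda$ joins $(y(0),-1)$ to $(0,0)$, and is known at time $-1$.

Put $Y_d=y(d)-y(-d)\ge0$. Since $y(x)-x$ is periodic, homogeneous data satisfy

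$$\langle Y_d\rangle=2d.\tag{8}$$

**Lemma 1.** *Suppose that in the frame $\lambda$ the noise is $N'+\Pi$, where $\xi[N']\le\kappa$, and $\Pi\ge0$ vanishes on paths that are zero on $[-1,-1/4]$. Put $d=2+2\kappa$. Then every minimizer ending in $[-1,1]$ satisfies, in that frame,*

$$\|\gamma\|+\Pi(\gamma)\le C(dY_d+d^2),$$

*with an absolute constant $C$.*

*Proof.* Let $\gamma$ go from $y$ to $x$, and let $w$ be $\gamma$ minus its chord. Up to a function of $x$, its cost in (7) is

$$\Psi(y)-xy+\tfrac12|\dot w|_2^2+N'(\gamma)+\Pi(\gamma),$$

where $\Psi$ is $\psi(y)+y^2/2$, recentered so that its minimum is $\Psi(0)=0$. The functions $\Psi(y)\mp dy$ have minimizers within $Y_d$ of the origin. Hence $\Psi(y)\ge d(|y|-Y_d)$.

The path which stays at 0 until time $-1/4$ and then goes straight to $x$ costs at most $2+4\kappa$. Also $\|\gamma\|\le2(1+|y|+|\dot w|_2)$. Comparing costs gives

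$$|y|+\tfrac12|\dot w|_2^2-2\kappa|\dot w|_2+\Pi(\gamma)\le dY_d+2+7\kappa,$$

which implies the claim. ∎

At time 0, let $\bar u_\tau(x)=[x-\gamma_{x,0}(-\tau)]/\tau$ be the mean velocity of the minimizer over the preceding time $\tau$.

**Lemma 2.** *As $\tau\to0$, $\bar u_\tau$ converges uniformly to a function $u$, equal to $\partial_x\phi$ almost everywhere. Put $R_\tau=\sup|u-\bar u_\tau|$, and let $\omega(r)$ be the oscillation of $u$ on $[-r,r]$. Then*

$$\|R_\tau\|_q\le C\tau^a\qquad(\tau\le1,\ a<h/z,\ q<\infty),\tag{9}$$

$$\|\omega(r)\|_p\le Cr^h\qquad(p<1/h).\tag{10}$$

*Moreover $\sup|u|$ has all moments. So does the $p$-variation $\mathrm{Var}_p(u)$ on the circle, for every $p>1/h$.*

*Proof.* Work in units $\ell$, with $\tau=\ell^z$. Let $\Theta$ be the supremum of $\|\gamma-\lambda\|$ over the minimizers ending in $[-1,1]$. Apply Lemma 1 with $\Pi=0$ and $\kappa=\xi(\lambda)$. Since $\kappa$ is independent of the data, (8) gives $\langle\Theta\rangle\le C$.

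In the frame of the chord of any of these minimizers, the noise has norm at most

$$\Xi=\xi^*(\lambda)\,[1+\log(1+\Theta)].$$

All moments of $\Xi$ are bounded uniformly in $\ell$. Comparing the minimizer with its chord gives $\frac12|\dot w|_2^2\le\Xi(1+2|\dot w|_2)$, so $|\dot w|_2\le C(1+\Xi)$. The straight path from the same starting point to $x+\alpha$ bounds $\phi(x+\alpha)$ from above. In the original units we obtain

$$|\bar u_s(x)-\bar u_\tau(x)|\le M\ell^h,\qquad\phi(x+\alpha)-\phi(x)-\alpha\bar u_\tau(x)\le M\ell^{1+h}\tag{11}$$

for $|x|,|\alpha|\le\ell$ and $\tau/2\le s\le\tau$, where $M=C(1+\Xi)^2$.

Use (11) at the scales $\ell_j=2^{-j/z}\ell$, covering $[-\ell,\ell]$ by $O(\ell/\ell_j)$ intervals. The largest $M$ at scale $\ell_j$ has $L^q$ norm at most $C(\ell/\ell_j)^{1/q}$. For $q>1/h$ we can sum over $j$. This proves convergence, and

$$\Big\|\sup_{|x|\le\ell}|u-\bar u_\tau|\Big\|_q\le C\ell^h.\tag{12}$$

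Covering the circle gives $\|R_\tau\|_q\le C\ell^{h-1/q}$, and (9) follows by taking $q$ large. With Borel–Cantelli, the second inequality in (11) gives $\phi(x+\alpha)-\phi(x)\le\alpha u(x)+o(\alpha)$ uniformly in $x$. Thus $\phi$ is Lipschitz, and $u=\partial_x\phi$ wherever the derivative exists.

The map $x\mapsto\gamma_{x,0}(-\tau)$ is monotone and commutes with unit translations. So $\bar u_\tau$ has only downward jumps, its total variation on the circle is at most $2/\tau$, and its mean variation on $[-r,r]$ is at most $4r/\tau$. As $u$ has zero mean, $\sup|u|\le2+2R_1$.

Take $\ell=rs^{(1-\eta)/h}$ with $s\ge1$ and $\eta>0$ small. Markov's inequality and (12) give

$$P\big(\omega(r)>3sr^h\big)\le4s^{-1-(1-\eta)z/h}+Cs^{-\eta q}.$$

Since $1+z/h=1/h$, this proves (10).

Finally, $v_j=\bar u_{2^{-j-1}}-\bar u_{2^{-j}}$ satisfies $\mathrm{Var}_p(v_j)^p\le C2^j(\sup|v_j|)^{p-1}$. If $p>1/h$, we can take $a(p-1)>1$ in (9). Then $\sum_j\mathrm{Var}_p(v_j)$ converges in every $L^q$. ∎

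**Remarks:**

- The proof of (9) uses only the upper bound in (5), and data at time $-\tau$ that are homogeneous and independent of the later force. The same is true of the bound on $\sup|u|$, with $\tau=1$, and of (10) for $p=1$, where one can take $\ell=r$.
- In particular the potentials of the flow started from rest are tight. Since (7) does not increase uniform distances, Krylov–Bogoliubov averaging gives a homogeneous steady state.
- These bounds hold uniformly for truncated forces. The convergence of the truncated potentials therefore implies mean square convergence of the velocities. So $u$ is a weak solution of the Burgers equation.

### II.3. Coalescence.

We first show that a minimizer cannot turn sharply, and cannot run along a high ridge of the potential. Fix an even, smooth, compactly supported $g$ with $g''(0)<-\pi^2$. Put $g_\Lambda(x)=\Lambda^2g(x/\Lambda)$ and $g_0=0$.

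**Lemma 3.** *Let the noise on $[-1,1]$ be $N'+\int_0^1g_\Lambda(\gamma)dt$, with $\xi[N']\le\kappa$ on both slabs and $\kappa\ge1$. Suppose that $\gamma$ minimizes the action between its ends, and that $|\gamma(-1)|,|\gamma(0)|\le1$. Then $\|\gamma\|\le C(\kappa+\Lambda)$, and $\Lambda\le C\kappa$.*

*Proof.* Let $v=|\dot\gamma|_2$, so that $|\gamma(1)|\le1+v$. Comparison with the chord gives

$$\tfrac12v^2\le\tfrac14(2+v)^2+C\Lambda^2+C\kappa(1+v).$$

This is the first claim.

If the second failed, there would be examples with $\Lambda/\kappa\to\infty$. The paths $\gamma/\Lambda$ are bounded in $H^1$, so a subsequence converges weakly and uniformly to a path $\chi$ with $\chi(-1)=\chi(0)=0$. After the action is divided by $\Lambda^2$, the contribution of $N'$ tends to zero. By lower semicontinuity, $\chi$ minimizes $\frac12\int_{-1}^1\dot\chi^2+\int_0^1g(\chi)$ between its ends.

Therefore $\chi$ is $C^1$, vanishes on $[-1,0]$, and solves $\ddot\chi=g'(\chi)$ afterwards. As $g'(0)=0$, it vanishes identically. But the second variation along $\sin\pi t$ on $[0,1]$ is $(\pi^2+g''(0))/2<0$, a contradiction. ∎

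**Proposition 4.** *For the noise $N_0$, let $\gamma_{x,t}$ be the leftmost minimizer from $(0,0)$ to $(x,t)$. Almost surely, the set $\{\gamma_{x,2}(1):|x|\le1\}$ is finite.*

As for coalescing Brownian motions [19], the proof balances two facts: few families of paths can be wide, and narrow families die quickly.

*Proof.* Let $\Omega_K$ be the event that $\gamma_{-1,2}$ and $\gamma_{1,2}$ stay in $[-K,K]$. Its probability tends to 1 as $K\to\infty$, so we fix $K$.

Partition the line into intervals $I$ of length $\eta$. For $t\ge1$ put

$$I_t=\{x\in[-K,K]:\gamma_{x,t}(1)\in I\}.$$

These are disjoint intervals, known at time $t$. Call $I$ a *survivor* if $\Omega_K$ holds and $I_2$ meets $[-1,1]$. A survivor has a minimizer $\gamma$ with $\gamma(t)\in I_t$ for all $t\in[1,2]$.

*Stage $j$* is the time interval $[1+2^{-j},1+2^{1-j}]$, divided into $2^j$ steps of duration $\ell_j^z=4^{-j}$. Call $I$ *wide* in stage $j$ if $|I_t|>\ell_j$ at one of the division times. By disjointness, at most $n_j=2K(2^j+1)/\ell_j$ intervals are wide in stage $j$.

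We claim that for $j\ge j_0(K)$, conditionally on the history before stage $j$,

$$P(I\text{ survives and is not wide in stage }j)\le q_j=\exp(-2^{j/2}).\tag{13}$$

Use units $\ell_j$, so that the steps are slabs. Let $x_n$ be the midpoint of $I_t$ at division time $n$, or 0 if $I_t$ is empty. Group the slabs into triples, and label one triple $[0,1],[1,2],[2,3]$. Let $\lambda_1$ be the line through $(x_0,0)$ and $(x_1,1)$, and $\lambda_2$ the line through $(x_1,1)$ and $(x_2,2)$. Fix $C_0\ge1$ with $P(\xi^*\le C_0)\ge1/2$. Call the triple *fatal* if the following three conditions hold:

1. On the first slab, $\xi^*(0)\le C_0$.
2. On the second slab, $\xi^*(\lambda_1)\le C_0$.
3. On the third slab, the noise in the frame $\lambda_2$ is $N'+\int g_\Lambda(\gamma)dt$, with $\xi[N']\le C_0$ and $\Lambda=\log^2j$.

Each frame is known before its slab begins. The shift $g_\Lambda$ has squared norm $C\Lambda^{4-2H}$. By (b) and (d), a triple is fatal with conditional probability at least $\frac1{16}\exp(-C\log^6j)$. There are $\lfloor2^j/3\rfloor$ triples, so for large $j$ the probability that none is fatal is at most $q_j$.

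It remains to see that a fatal triple excludes the event in (13). On that event, $|\gamma(n)-x_n|\le1$ at all division times. Since $|x_n|\le K/\ell_j$, condition 1 gives $\xi(\lambda_1)\le Cj$ on the first slab. Apply Lemma 3 with $\Lambda=0$ to the first two slabs, in the frame $\lambda_1$. It gives $\|\lambda_2-\lambda_1\|\le Cj$ on the second slab. By condition 2, $\xi(\lambda_2)\le C\log j$ there.

Now apply Lemma 3 to the last two slabs, in the frame $\lambda_2$. It gives $\log^2j\le C\log j$, which is false for large $j$. This proves (13).

Since $q_j\to0$, almost surely every survivor is wide in some stage $j\ge j_0$. Take the smallest such $j$. Either $j=j_0$, or the survivor is not wide in stage $j-1$, which follows stage $j$ in time. The mean number of survivors is therefore at most

$$n_{j_0}+\sum_{j>j_0}n_jq_{j-1}<\infty .$$

This bound does not depend on $\eta$. Fatou's lemma, as $\eta\to0$, completes the proof. ∎

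**Corollary 5.** *Fix a time interval and take the noise $N_0$. With probability tending to 1 as $\eta\to0$, all leftmost minimizers across it with both ends in $[-\eta,\eta]$ pass through one point at the middle time.*

*Proof.* By scaling, take the interval $[0,2]$. By (b), the probability that $\gamma_{x,2}(1)\ne\gamma_{x+2\eta,2}(1)$ depends neither on $x$ nor on the common starting point. Proposition 4 says that the monotone map $x\mapsto\gamma_{x,2}(1)$ is a step function on $[-1,1]$. Averaging over $|x|\le1/2$ shows that this probability tends to zero.

Thus, with high probability, the minimizers $-\eta\to-\eta$ and $-\eta\to\eta$ agree at time 1. By time reversal, so do $-\eta\to\eta$ and $\eta\to\eta$. All the others lie between the first and the last of these. ∎

## III. Structure functions in space and time.

### III.1. The small scale field.

We return to the steady state on the circle. Rescale the potential and remove its affine part:

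$$\Phi_r(x)=r^{-1-h}\big[\phi(rx,0)-\phi(0,0)-x\,(\phi(r,0)-\phi(0,0))\big].\tag{14}$$

**Proposition 6.** *Let $G$ be a Lipschitz functional on $C[-L,L]$, with $L\ge1$ and $|G|\le1$. There is a constant $c(G)$, depending only on $G$ and $\beta$, such that for every $\theta>0$,*

$$\langle G(\Phi_r)\,|\,\mathcal F_{-\theta}\rangle\to c(G)\quad\text{in }L^1\text{ as }r\to0 .$$

Forcing minimizers through a narrow passage is a standard way to prove ergodicity [5]. Here the passage must be a single point, because we then magnify the solution without limit.

*Proof.* **A bottleneck.** Fix $0<\delta\le1/4$. Take the noise $N_0$ on $[-1,0]$, and divide this slab into successive quarters $Q_1,\dots,Q_4$. We choose constants in the following order.

- Choose $\kappa$ so that the norm $\xi$ of the noise restricted to one quarter exceeds $\kappa$ with probability at most $\delta$.
- Put $d=2+2(4\kappa+1)$, and call the data *good* if $Y_d\le2d/\delta$. By (8), this has probability at least $1-\delta$. For good data and $\xi[N']\le4\kappa+1$, Lemma 1 gives $\|\gamma\|+\Pi(\gamma)\le K$, where $K$ does not depend on $\Pi$.
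- Choose $\eta$ so that the event of Corollary 5 on $Q_2$ has probability at least $3/4$.
- Put $\Pi(\gamma)=m\int_{Q_1\cup Q_3}\tilde g(\gamma)dt$. Here $\tilde g\ge0$ is smooth, $\tilde g(0)=0$, and $\tilde g(x)=1$ for $|x|\ge\eta/2$. Choose $m$ with $m\min(1/4,\eta^2/4K^2)>K$.

With this $m$, the bound $\|\gamma\|+\Pi(\gamma)\le K$ forces $|\gamma|\le\eta$ at both ends of $Q_2$.

Let $B$ be the event that $N_0-\Pi$ has norm at most $\kappa$ on each of $Q_1,Q_2,Q_3$, and that the event of Corollary 5 occurs on $Q_2$. By independence of the quarters and by (d), $\pi_0=P(B)>0$. On $B$, let $\mathcal A(x)$ be the least action from the common point in $Q_2$ to $(x,0)$. It depends only on the noise.

Suppose that the data are good, that $N_0$ is the noise in their predicted frame, that $B$ occurs, and that the norm on $Q_4$ is at most $\kappa$. Then every $x\in[-1,1]$ has a minimizer through the common point. So on $[-1,1]$ the potential at time 0 equals $\mathcal A$ up to an affine function, whatever the good data were.

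Put $\rho_j=4^{-j/z}/L$. Let $\mathcal A_j$ be $\mathcal A$ rescaled as in (14) with $r=\rho_j$, and put $a_j=\langle G(\mathcal A_j)\,|\,B\rangle$.

**Comparison with the flow.** Let $\ell_j=r/\rho_j$ and $\theta_j=\ell_j^z$, so that $\theta_{j-1}=\theta_j/4$. Define

$$M_j=\langle G(\Phi_r)\,|\,\mathcal F_{-\theta_j}\rangle .$$

Fix $j\ge1$. In units $\ell_j$ and in the predicted frame, the true noise on $[-\theta_j,0]$ is a copy of $N_{\ell_j}$, independent of $\mathcal F_{-\theta_j}$. Using extra randomness, attach to it a copy of $N_0$ as in (6).

Put $b_j=P(B\,|\,\mathcal F_0)$. The pair of noises has independent increments, and $B$ involves only the first three quarters. Hence $b_j$ is $\mathcal F_{-\theta_{j-1}}$-measurable, and $\langle b_j|\mathcal F_{-\theta_j}\rangle=\pi_0$.

In the situation described above, if also $\xi[N_{\ell_j}-N_0]\le1$, Lemma 1 applies to both noises. The two potentials then differ on $[-1,1]$ by at most $(1+K)\,\xi[N_{\ell_j}-N_0]$. Since the noise on $Q_4$ is independent of $B$, (6) gives, for good data,

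$$\big|\langle b_jG(\Phi_r)\,|\,\mathcal F_{-\theta_j}\rangle-\pi_0a_j\big|\le2\pi_0\delta+o(1).$$

The error $o(1)$ is deterministic and tends to zero with $r$ at fixed $j$. On the other hand, the measurability of $b_j$ gives

$$\langle b_jG(\Phi_r)\,|\,\mathcal F_{-\theta_j}\rangle=\pi_0M_j+\langle b_j(M_{j-1}-M_j)\,|\,\mathcal F_{-\theta_j}\rangle .$$

Allowing for data that are not good, we obtain

$$\|M_j-a_j\|_1\le4\delta+\pi_0^{-1}\|M_{j-1}-M_j\|_1+o(1).\tag{15}$$

**Averaging over scales.** The differences $M_{j-1}-M_j$ are orthogonal, so their mean squares sum to at most 1. Average (15) over $j=1,\dots,n$, with $n\ge(\pi_0\delta)^{-2}$. By Cauchy–Schwarz the middle term contributes at most $\delta$.

For small $r$ we have $\theta_n<\theta$. Conditioning on $\mathcal F_{-\theta}$ then gives

$$\limsup_{r\to0}\Big\|\langle G(\Phi_r)\,|\,\mathcal F_{-\theta}\rangle-\frac1n\sum_{j=1}^na_j\Big\|_1\le5\delta .$$

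The constant $n^{-1}\sum a_j$ depends only on $\delta$, $G$ and $\beta$. By this inequality, its values for $\delta$ and $\delta'$ differ by at most $5\delta+5\delta'$. They converge as $\delta\to0$, which proves the proposition. ∎

By (10), the functions $\Phi_r$ are tight on compact sets, so they converge in law. By (12) and the bound on $\Theta$, the velocity $U$ is the limit in probability, as $\theta\to0$, of the slope of the line predicted at time $-\theta$. Proposition 6 therefore shows that the limit of $\Phi_r$ is independent of $U$.

Put $V_\epsilon(x)=\epsilon^{-h}[u(\epsilon x,0)-U]$. By (10), uniformly in $\epsilon$,

$$\Big\|V_\epsilon(x)-\frac{\Phi_\epsilon(x+\alpha)-\Phi_\epsilon(x)-\Phi_\epsilon(\alpha)}{\alpha}\Big\|_1\le C\alpha^h .$$

Letting $\epsilon\to0$ and then $\alpha\to0$, we find

$$(U,V_\epsilon)\to(U,V)\quad\text{in finite dimensional distributions},\tag{16}$$

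where $V$ is independent of $U$ and its law depends only on $\beta$. Homogeneity gives $V$ stationary increments. The existence of the limit makes it self-similar of index $h$. By (10), moments of order below $1/h$ converge.

This includes order 3, because $\beta>-1$. Let $\Sigma(r)=\langle(u(r,0)-U)^3\rangle$. Since $u$ is a weak solution with all moments, Itô's formula applies to the squared modulus of each Fourier coefficient. Stationarity gives, mode by mode, the Kármán–Howarth relation [1,3]

$$\tfrac16\Sigma'+\tfrac12\Gamma''=0 .$$

Both $\Sigma$ and $\Gamma'$ are odd, so $\int_0^r\Sigma=-3\Gamma(r)$. As $3h+1=2H$, (5) gives

$$\langle V(1)^3\rangle=-6H=-3(1-\beta).\tag{17}$$

In particular $V$ is not zero and $U$ is not constant.

### III.2. Low orders and sweeping.

Let $(r,\tau)/\epsilon\to(x,t)$ as $\epsilon\to0$, with $\tau\ge0$. Put $X(y)=\gamma_{y+r,\tau}(0)$. The mean velocity of this minimizer on $[-\tau,0]$ is twice its mean on $[-\tau,\tau]$ minus its mean on $[0,\tau]$. Three applications of (9) therefore give, uniformly in $y$,

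$$|u(y+r,\tau)-u(X(y),0)|\le\Delta,\qquad|y+r-X(y)-\tau u(y+r,\tau)|\le\tau\Delta,\tag{18}$$

where $\|\Delta\|_q\le C\tau^a$. Since $h/z>h$, we can take $a>h$. Thus $\|\Delta\|_q=o(\epsilon^h)$ for every $q$. Moreover

$$|X(y)-y|\le\epsilon W,\qquad W=C(1+\sup|u(\cdot,0)|+\Delta),$$

and all moments of $W$ are bounded.

At $y=0$ we get $|u(r,\tau)-U|\le\omega(\epsilon W)+\Delta$. For $p<1/h$, Hölder's inequality and (10), used with an exponent between $p$ and $1/h$, give

$$\langle\omega(\epsilon W)^p\rangle\le\sum_{n\ge1}\langle\omega(\epsilon n)^p\,1_{W\ge n-1}\rangle\le C\epsilon^{ph}.\tag{19}$$

In particular $u(r,\tau)\to U$. So $X(0)/\epsilon\to Z=x-Ut$ in probability, and

$$\epsilon^{-h}[u(r,\tau)-U]=V_\epsilon(X(0)/\epsilon)+o(1).$$

The function $V_\epsilon$ has jumps and its argument is random. We must therefore check that $Z$ does not select its exceptional points.

Fix $\eta>0$ and $0<\alpha<1$. Let $O(s)$ be the event that $V_\epsilon$ oscillates by more than $\eta$ on $[s-2\alpha,s+2\alpha]$. The probability that it does so on $[Z-\alpha,Z+\alpha]$ is at most

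$$P(|Z|>K)+\frac1{2\alpha}\int_{|s|\le K+1}P\big(|Z-s|\le\alpha,\ O(s)\big)\,ds .$$

Translate space by $\epsilon s$. This replaces $O(s)$ by $O(0)$, and $U$ by $u(-\epsilon s,0)=U+o(1)$. The integrand is thus at most $P(|Z-s|\le2\alpha,\ O(0))+o(1)$. After integration, and by (10), the second term is at most

$$2P(O(0))+o(1)\le C\alpha^h/\eta+o(1).$$

Since $K$ is arbitrary, we may replace $V_\epsilon(X(0)/\epsilon)$ by $V_\epsilon^\alpha(Z)$, where the superscript denotes linear interpolation on $\alpha\mathbb Z$. The error tends to zero in probability as $\epsilon\to0$ and then $\alpha\to0$.

By (16), $V_\epsilon^\alpha(Z)$ converges in law to $V^\alpha(Z)$, jointly with $U$. Since $Z$ is independent of $V$, we have $\|V^\alpha(Z)-V(Z)\|_1\le C\alpha^h$. The argument applies to finitely many points $(x,t)$ at once. This proves (2).

The bound (19), with a slightly larger exponent, gives uniform integrability. By independence and self-similarity,

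$$\epsilon^{-ph}S_p(r,\tau)\to\langle|V(x-Ut)|^p\rangle=C_p\langle|x-Ut|^{ph}\rangle .$$

The limit is continuous in $(x,t)$. It is positive away from the origin, because $U$ is not constant. Taking $\epsilon=|r|+\tau$ and using compactness of the set of directions gives (3).

### III.3. High orders and shocks.

Let $p>1/h$, keep the notation of III.2, and write $u=u(\cdot,0)$. Now $\langle\Delta^p\rangle=o(\epsilon)$. By homogeneity and (18), it suffices to find the limit of the mean of

$$T_\epsilon=\frac1\epsilon\int_0^1|u(X(y))-u(y)|^pdy .$$

**Small jumps.** For any $p'>1/h$, covering the circle by intervals of length about $d$ gives

$$\int_0^1\big(\mathrm{osc}_{[y-d,y+d]}\,u\big)^{p'}dy\le Cd\,\mathrm{Var}_{p'}(u)^{p'}.\tag{20}$$

With $p'=p$ and $d=\epsilon W$, Lemma 2 shows that $T_\epsilon$ is uniformly integrable. It is enough to prove convergence in probability. We may thus pass to subsequences along which the error terms vanish almost surely.

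Only finitely many shocks have $J\ge\eta$. At distance more than $\epsilon W$ from them, $|u(X(y))-u(y)|\le2\eta$ for small $\epsilon$. Choose $1/h<p'<p$. By (20), this region contributes at most $CW\eta^{p-p'}\mathrm{Var}_{p'}(u)^{p'}$, which vanishes with $\eta$.

**One shock.** Near a shock at $y_0$, write $y=y_0+\epsilon s$ and $X(y)=y_0+\epsilon s'$. If $t=0$, (18) gives $s'\to s+x$.

If $t>0$, we show that the noise is negligible in (7). Use units $\ell=\tau^{1/z}$, noting that $\ell\ll\epsilon$. Take as frame the nearest to $y_0$ of the constant paths in $\ell\mathbb Z$. By a union bound over the circle, its norm $\xi$ is at most $\log(1/\ell)$ with probability tending to 1.

Consider a path whose ends are within $O(\epsilon)$ of $y_0$. Its norm in this frame is at most $O(\epsilon/\ell)+2|\dot w|_2$. The effect of the last term is absorbed by the kinetic cost $\frac12|\dot w|_2^2$. In the original units, the least action between such ends is therefore the kinetic action of the chord, up to a common constant and an error

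$$O(\xi\ell^h\epsilon+\xi^2\ell^{1+h})=o(\epsilon).$$

Also $\phi(y_0+\epsilon s',0)-\phi(y_0,0)=\epsilon\min(u_-s',u_+s')+o(\epsilon)$. Hence every limit point of $s'$ minimizes

$$\min(u_-s',u_+s')+\frac{(s+x-s')^2}{2t}.$$

For $s+x<ct$ the only minimizer is $s+x-u_-t<0$. For $s+x>ct$ it is $s+x-u_+t>0$.

So, for all $t\ge0$, the points $y$ and $X(y)$ lie on opposite sides of the shock for a set of $s$ whose length tends to $|x-ct|$. The shock contributes $J^p|x-ct|$. Letting $\eta\to0$, we obtain

$$\epsilon^{-1}S_p(r,\tau)\to\Big\langle\sum_iJ_i^p|x-c_it|\Big\rangle.\tag{21}$$

By Lemma 2 this limit is finite and continuous in $(x,t)$.

**Positivity.** We show that shocks of arbitrarily large speed have positive probability. Then (21) is positive for every $(x,t)\ne0$.

Choose a smooth $\phi_0$ of period $1/n$, with $n$ so large that (d) applies. Require that $\phi_0(y)+y^2/2$ have exactly two minimizers $y_-<y_+$, with $y_-+y_+\ne0$. Two narrow wells of suitable depths in each period achieve this.

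For large $\Lambda$, shift the noise by $s^{-1}\int\Lambda\phi_0(\gamma)dt$ during the last time $s$ of a slab. For small $s$, this functional differs from the value of $\Lambda\phi_0$ at the endpoint by at most $\|\gamma\|$. By (d), with positive probability the noise is this shift plus a noise of bounded norm, while the initial potential has bounded oscillation. Then (7) gives

$$\mathrm{osc}(\phi-\Lambda\phi_0)\le K$$

at the end of the slab, with $K$ independent of $\Lambda$.

Put $\tau=1/\Lambda$. Condition on the event that some translate of $\phi(\cdot,-\tau)$ satisfies this inequality. The event has positive probability, is translation invariant, and belongs to $\mathcal F_{-\tau}$. By the first remark in II.2, (9) still holds with the same constant.

Measure positions relative to that translate. On $[-\tau,0]$, minimizers have $|\dot\gamma|_2=O(\Lambda^{1/2})$ and noise $O(\Lambda^{1/2})$, in conditional probability. Divide (7) by $\Lambda$. The starting point $\gamma_{x,0}(-\tau)$ then minimizes $\phi_0(y)+(x-y)^2/2$ up to $o(1)$, uniformly in $x$.

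On a small fixed interval around $x=0$, this monotone map therefore takes values only near $y_-$ and $y_+$. It is near $y_-$ at the left end and near $y_+$ at the right end, so it jumps from one neighborhood to the other. By (9), $u$ has a shock there with $u_\pm/\Lambda$ close to $-y_\pm$. Its speed is close to $-\Lambda(y_-+y_+)/2$, which is unbounded in $\Lambda$.

Compactness of the set of directions now gives (4). This completes the proof of the theorem. ∎

## IV. Remarks on intermittency and dynamics.

**The exponents.** In space, in time and along every mixed direction, $\zeta_p=\min(-p\beta/3,1)$. At $p=1/h$, Hölder's inequality gives $S_p=(|r|+\tau)^{1+o(1)}$.

The value $\zeta_4=(2-\beta)/3$ of [1] lies strictly below this throughout the range where it was proposed. So do the values $(3-4\beta)/6$ and $(5-\beta)/6$ for $\zeta_5$. A signed moment is bounded by the absolute one, so all three are excluded as asymptotic exponents.

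**A two-time 4/5 law.** From (2), (17) and (19),

$$\langle(u(r,\tau)-U)^3\rangle=-3(1-\beta)\,\big\langle\mathrm{sgn}(r-U\tau)\,|r-U\tau|^{-\beta}\big\rangle+o\big((|r|+\tau)^{-\beta}\big).$$

Similarly, for $p<1/h$, the ratio $S_p(0,\tau)/S_p(\tau,0)$ tends to $\langle|U|^{ph}\rangle$. Both relations involve only the one-point distribution of the velocity. The speed that converts time into distance is $\langle|U|^{ph}\rangle^{1/(ph)}$, which depends on the order.

**The wave equation.** For $k\ne0$, the Fourier transform in $r$ of the limit $C_2\langle|r-U\tau|^{2h}\rangle$ is proportional to $|k|^{-1-2h}\langle e^{-ikU\tau}\rangle$. It satisfies the wave equation with speed $\langle U^2\rangle^{1/2}$ at $\tau=0$, in agreement with the factorization used in [1,10].

It satisfies no closed wave equation for $\tau>0$, whatever the speed $v$. Such an equation would give $\langle(U^2-v^2)e^{-i\theta U}\rangle=0$ for all $\theta$, and hence $U=\pm v$. A velocity with two values would have $V=0$, contrary to (17).

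**What remains open.** We have no closed form for $C_p$ and no rate of convergence. We have not shown that the odd signed moments of $V$ beyond the third are nonzero. The proof does not cover positive viscosity or the endpoint $\beta=-1$. It uses the ordering of characteristics, which has no counterpart for the Navier–Stokes equation.
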